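\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\dv}{\operatorname{div}}

\title[Local existence with arbitrary infinity]{Local Existence of Einstein Metrics with Arbitrary Conformal, CR or Quaternionic Contact Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every smooth conformal, strictly pseudoconvex CR, or quaternionic contact structure on a manifold $M$ of dimension $n\geq3$, compact or not, is the conformal infinity of an Einstein metric on a collar of $M$. For closed conformal manifolds, the undetermined term of the Fefferman-Graham expansion can also be prescribed up to an arbitrarily small error.
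\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ denote the real numbers, the complex numbers or the quaternions. For $m\geq2$ let $N$ be the simply connected nilpotent group with graded Lie algebra $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2=\K^{m-1}\oplus\mathrm{Im}\,\K$. The hyperbolic space $\K H^m$ is $N\times\R$ with the metric
\begin{equation}\label{g0}
g_0=dt^2+e^{2t}\gamma+e^{4t}\gamma',
\end{equation}
where $\gamma,\gamma'$ are suitable left invariant metrics on $\mathfrak n_1,\mathfrak n_2$. Writing $n_i=\dim\mathfrak n_i$, we set
\[ n=n_1+n_2,\qquad Q=n_1+2n_2,\qquad \lambda=n_1+4n_2, \]
so that $\Ric(g_0)=-\lambda g_0$.

Following Biquard \cite{Biq} (see also \cite{BM}), consider an $n$-manifold $M$ with a distribution $\V_1$ and a conformal class $[\gamma]$ of metrics on $\V_1$. We call this a {\em $\K$-conformal structure} if at each point the graded Lie algebra $\V_1\oplus TM/\V_1$ is isomorphic to $\mathfrak n$ by a map which is isometric on $\V_1$. In the real case it is an ordinary conformal class. In the complex case, where we take $TM/\V_1$ to be oriented, it is a strictly pseudoconvex, partially integrable almost CR structure. In the quaternionic case it is a quaternionic contact structure. A representative $\gamma$ determines a metric $\gamma'$ on $TM/\V_1$, so once a complement $\V_2$ of $\V_1$ is chosen, \eqref{g0} defines a metric on $X=M\times\R$. We put $x=e^{-t}$ and attach $M=\{x=0\}$ to $X$, obtaining $\overline X=M\times[0,\infty)$. A metric asymptotic to $g_0$ as $x\to0$ has {\em conformal infinity} $(\V_1,[\gamma])$. The basic question is which structures arise in this way from Einstein metrics.

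Complete Einstein fillings of structures near the standard sphere were found by Graham-Lee \cite{GL} in the real case and by Biquard \cite{Biq} in general. Cheng-Yau \cite{CY} treated the boundaries of strictly pseudoconvex domains in Stein manifolds. For further perturbation results see Lee \cite{Lee} and Matsumoto's survey \cite{Mat}, which raises the problem of CR structures far from the known examples. On the other hand, Gursky-Han \cite{GH} found conformal classes on $\mathbf S^7$ with no Einstein filling on the ball.

It is therefore natural to ask only for a metric near $M$. For real analytic data there are results of Fefferman-Graham \cite{FG}, LeBrun \cite{LeB} and Kichenassamy \cite{Ki} in the conformal case, of Biquard \cite{Biq} for quaternionic contact structures in dimension at least $11$, and for CR $3$-manifolds see Marugame \cite{Mar}. For smooth data, Gursky-Sz\'ekelyhidi \cite{GS} solved the problem when $M$ is closed and $\K=\R$. Theirs is the closest earlier work, and the only general existence theorem for smooth data that we know of. Our main result removes both restrictions.

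\begin{thm}\label{thm:main}
Let $(\V_1,[\gamma])$ be a smooth $\K$-conformal structure on a connected manifold $M$ without boundary, of dimension $n\geq3$ and not necessarily compact. Let $l\geq n$. There are a smooth function $\rho>0$ on $M$ and a smooth metric $g_+$ on $\{(y,x):0<x\leq\rho(y)\}$ such that:

\smallskip
\noindent $(i)$ $\Ric(g_+)+\lambda g_+=0$.

\smallskip
\noindent $(ii)$ The conformal infinity of $g_+$ is $(\V_1,[\gamma])$. Indeed, for suitable $\gamma$ and $\V_2$,
\[ |\nabla^j(g_+-g_0)|_{g_0}=O(x),\qquad 0\leq j\leq l, \]
locally uniformly on $M$. If $\K=\R$, then $x^2g_+$ is $C^{n-1}$ up to $M$.
\end{thm}

No embeddability or further integrability is assumed. Thus the theorem covers non-embeddable CR $3$-manifolds, and all quaternionic contact structures in dimension $7$.

We also obtain more in the setting of \cite{GS}. There, a {\em formal solution} is a metric $g_F=x^{-2}(dx^2+\gamma_x)$ with $\gamma_0=\gamma$ and $\Ric(g_F)+ng_F=O(x^\infty)$, where $\gamma_x$ has a termwise differentiable expansion in powers of $x$ and $x^n\log x$. By \cite{FG} the expansion is determined by $\gamma$ and the {\em Neumann datum} $\sigma$, the trace-free part of the coefficient of $x^n$. Only the divergence of $\sigma$ is constrained.

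\begin{thm}\label{thm:neumann}
Let $\K=\R$, let $M$ be closed with $n\geq3$, and let $g_F$ be a formal solution. Given $l\geq0$ and $\epsilon>0$, there are a smooth trace-free symmetric tensor $\kappa$ on $M$ with $\Vert\kappa\Vert_{C^l}<\epsilon$ and a smooth metric $g_+$ on a collar of $M$ such that
\[ \Ric(g_+)+ng_+=0,\qquad |g_+-g_F-x^{n-2}\kappa|_{g_0}=O(x^{n+1/2}). \]
\end{thm}

The metric $g_+$ has Neumann datum $\sigma+\kappa$. So for each fixed smooth $\gamma$, the Neumann data of actual Einstein metrics are $C^\infty$-dense among those allowed formally. The collar depends on $l$ and $\epsilon$, and we do not claim that $\kappa$ can be taken to vanish.

The proof in \cite{GS} solves a boundary value problem on a thin collar, using the Fourier transform on $N=\R^n$. Our approach has no inner boundary condition. We work on a fixed region, and look for a metric whose Einstein tensor vanishes near infinity. The Einstein tensor is divergence-free, and we show that its linearization reaches all divergence-free tensors up to a finite dimensional space. We then approximate divergence-free tensors by ones vanishing near infinity, and conclude with an open mapping theorem. The obstructions to this approximation are fluxes against infinitesimal automorphisms of $M$. We show that they vanish when $M$ is closed, and do not arise otherwise. For noncompact $M$ the construction is repeated along an exhaustion.

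Several ingredients come from earlier work. The use of the Bianchi operator with the maximum principle is from \cite{GL}. The approximate solution and the parametrix at infinity follow \cite{GL,Biq}. Fundamental solutions of the symmetric divergence equation supported in cones are due to Mao-Tao \cite{MT}. Flux obstructions to approximating divergence-free fields go back to Heywood \cite{He}. Finite dimensional corrections are used in a similar spirit in \cite{GS} and in the density theorem of Corvino-Schoen \cite{CoS}.

Section \ref{sec:nonlinear} deduces Theorems \ref{thm:main} and \ref{thm:neumann} from three linear results. These are proved in Sections \ref{sec:lin} and \ref{sec:div}.

\section{The nonlinear problem}\label{sec:nonlinear}

We use local orthonormal frames $e_1,\dots,e_n$ of $(M,\gamma+\gamma')$ with $e_a\in\V_{w_a}$, $w_a\in\{1,2\}$, which correspond at each point to a fixed basis of $\mathfrak n$. Put $Z_0=\partial_t$ and $Z_a=x^{w_a}e_a$. A tensor is {\em regular} if its components in this frame are smooth on $\overline X$. The brackets of the frame are regular, and at $x=0$ they agree with those on $\K H^m$. For $\theta\in C^\infty(\overline X)$, the form $x^{-1}d\theta$ is regular. At $p=(y,\tau)\in M\times\R$ we have the chart
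\[ \Psi_p(z,s)=\Big(\exp\big(\textstyle\sum_a e^{-w_a\tau}z^ae_a\big)(y),\ \tau+s\Big), \]
where $\exp$ is the time one flow. As $\tau\to\infty$ with $y$ in a compact set, the frame $\Psi_p^*Z_a$ converges smoothly on compact sets to the left invariant frame. Hence $\Psi_p^*g_0$ converges to the metric of $\K H^m$.

For $j\geq-1$, let $H^j_\delta$ be the space of tensors $u\in H^j_{loc}(X)$ such that
\[ e^{\delta t(p)}\Vert\Psi_p^*u\Vert_{H^j(\text{small ball})}\to0\quad\text{as }t(p)\to\infty, \]
locally uniformly on $M$. The suprema of this quantity over compact subsets of $\overline X$ make $H^j_\delta$ a Fr\'echet space, in which $C_c^\infty(X)$ is dense.

A {\em tent} is a set $U=\{0<x<\phi(y)\}$, where $\phi\geq0$ is Lipschitz with compact support. We call $\phi$ its height, and the Lipschitz constant its slope. We write $U'\Subset U$ if the heights satisfy $\phi'<\phi$ on $\operatorname{supp}\phi'$. The restrictions to $U$ of elements of $H^j_\delta$ form a Banach space $H^j_\delta(U)$, with a quotient norm $\Vert\cdot\Vert_{j,\delta}$. When we work inside a fixed tent $\Omega$, smaller tents are given the quotient norms from $\Omega$. The inclusion $H^j_\delta(U)\subset H^{j'}_{\delta'}(U)$ is compact for $j'<j$ and $\delta'<\delta$. We write $\chi_\tau=\chi(t-\tau)$, where $\chi$ is smooth, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$.

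Fix an integer $k\geq n+3$, put $w=\max w_a$ and $\nu=Q-\frac14$, and choose $\mu$ with
\begin{equation}\label{weights}
Q+w<\mu<2\nu,\qquad \delta(Q-\delta)+\lambda>0\ \text{ for }0\leq\delta\leq\mu-1.
\end{equation}
This is possible because at $\delta=Q+w-1$ the last expression equals $n$ if $\K=\R$, and $2n_2-1$ otherwise.

Let $E(g)=\Ric(g)+\lambda g$. Let $\mathsf JS$ denote $S-\frac12(\mathrm{tr}\,S)g$ with both indices raised, and let $\G(g)=\mathsf JE(g)$ be the Einstein tensor. The map $\mathsf J$ is invertible, and $\dv_g\G(g)=0$. With
\[ \beta v=-\dv v+\tfrac12d\,\mathrm{tr}\,v,\qquad L=\Delta_L+2\lambda,\qquad P=\nabla^*\nabla-\Ric, \]
where $\Delta_L$ is the Lichnerowicz Laplacian, we have (see \cite{Besse})
\begin{equation}\label{identities}
DE(v)=\tfrac12Lv-\delta^*\beta v,\qquad 2\beta\delta^*=P,\qquad \dv\mathsf JS=-(\beta S)^\sharp .
\end{equation}
A metric $\hat g$ on $X$ is {\em admissible} if $\hat g-g_0\in H^{k+2}_0$ and $E(\hat g)\in H^k_\nu$. For such a metric, Kato's inequality and a direct calculation give
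\begin{equation}\label{kato}
\begin{aligned}
-\Delta|\omega|+(\lambda+o(1))|\omega|&\leq|P\omega|\qquad\text{where }\omega\neq0,\\
(-\Delta+\lambda)e^{-\delta t}&=\big(\delta(Q-\delta)+\lambda+o(1)\big)e^{-\delta t},
\end{aligned}
\end{equation}
as $t\to\infty$, locally uniformly on $M$. Our first lemma provides an admissible metric.

\begin{lem}\label{lem:approx}
There is a regular metric $g=dt^2+g_t$ on $X$ with $g-g_0=O(x)$ and $E(g)=O(x^Q)$. It is invariant under all diffeomorphisms of $M$ preserving $\V_1$, $\V_2$ and $\gamma$.
\end{lem}

\begin{proof}
We have $E(g_0)=O(x)$. Suppose that $g$ has the stated form and $E(g)=O(x^j)$, where $1\leq j<Q$. On $x^j$ times a regular tensor, $L$ and $P$ act modulo $O(x^{j+1})$ by the same matrices as on $\K H^m$. These are invertible by Lemma \ref{lem:model} below. Choose $v$ of this form with $Lv=-2E(g)+O(x^{j+1})$. Then $E(g+v)=-\delta^*\beta v+O(x^{j+1})$, and the Bianchi identity gives $P\beta v=O(x^{j+1})$. So $\beta v$ and $E(g+v)$ are $O(x^{j+1})$.

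For a regular one-form $\zeta$, adding $\delta^*(x^j\zeta)$ to $v$ changes $E(g+v)$ by $O(x^{2j})$. Modulo $O(x^{j+1})$, the $00$ and $0a$ components of this tensor are $-jx^j\zeta_0$ and $-\frac12(j+w_a)x^j\zeta_a$. We use it to remove the components of the leading term of $v$ involving $dt$, and keep only the leading term. Now replace $g_t$ by $g_t\exp(g_t^{-1}v)$, and continue by induction. Each step is canonical, which gives the invariance.
\end{proof}

From now on $g$ denotes this metric.

\subsection{The linear results}
Let $\hat g$ be admissible, let $\Omega$ be a tent, and fix a number $\Lambda$ no smaller than its slope. An operator on tensors over $\Omega$ is {\em causal} if it preserves the property of vanishing on $U$, for each tent $U\subset\Omega$ of slope at most $\Lambda$. It then induces an operator over $U$, of no larger norm. We always take $\Lambda$ large enough for the tents under consideration.

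\begin{thm}\label{thm:B}
There is a bounded causal operator $B:H^{k-1}_\mu(\Omega)\to H^k_\mu(\Omega)$, from vector fields to symmetric contravariant $2$-tensors, with $\dv_{\hat g}B=I$.
\end{thm}

Consider the following spaces of symmetric contravariant $2$-tensors, with the graph norm:
\[ \D=\{T\in H^k_\nu(\Omega):\dv_{\hat g}T\in H^{k-1}_\mu(\Omega)\},\qquad \Z=\{T\in\D:\dv_{\hat g}T=0\}. \]
The operator $\Pi=I-B\dv_{\hat g}$ is a causal projection of $\D$ onto $\Z$. For $v\in H^{k+2}_\nu$, the difference $\dv_{\hat g+v}-\dv_{\hat g}$ has order zero, with coefficients in $H^{k+1}_\nu$. Since $\mu<2\nu$, the space $\D$ is the same for $\hat g$ and $\hat g+v$. By the Bianchi identity, $v\mapsto\G(\hat g+v)$ is a smooth map from a neighborhood of $0$ in $H^{k+2}_\nu(\Omega)$ to $\D$. The map we will study is
\[ \Phi(v)=\Pi\,\G(\hat g+v)\in\Z. \]

\begin{thm}\label{thm:codim}
Let $\Omega'\Subset\Omega$. The sum of $\mathrm{Im}\,D\Phi_0$ and $\{T\in\Z:T|_{\Omega'}=0\}$ contains a closed subspace of $\Z$ of finite codimension.
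\end{thm}

For an open set $M'\subset M$, let $\D_{M'}$ be the closure in $\D$ of the restrictions of tensors in $C_c^\infty(M'\times\R)$.

\begin{thm}\label{thm:dense}
Suppose that $\hat g-g\in H^{k+2}_\nu$.
\begin{enumerate}
\item[(a)] Let $K\subset M$ be compact, and suppose that no component of $M'=M\setminus K$ is relatively compact in $M$. If $T\in\D$ vanishes over a neighborhood of $K$, then $T\in\D_{M'}$.
\item[(b)] Let $M$ be closed and $\Omega=\{0<x<2\}$. Suppose that all automorphisms of $(\V_1,[\gamma])$ preserve $\gamma$ and $\V_2$. Then $\G(g)\in\D_M$.
\end{enumerate}
\end{thm}

\subsection{The perturbation argument}
Suppose that a metric $\tilde g$ has $E(\tilde g)=0$ on a tent $U$. We call it {\em unobstructed on $U$} if there is a tent $\tilde U\supset U$ with the following property: for each $T\in H^k_\nu(\tilde U)$ with $\dv_{\tilde g}T=0$, there is $v\in H^{k+2}_\nu$ with $D\G_{\tilde g}v=T$ on $U$.

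Let $U'\subset\Omega'\Subset\Omega$ be tents, where $U'$ may be empty. The sets
\[ U_\tau=U'\cup\big(\Omega'\cap\{t>\tau\}\big) \]
are tents of uniformly bounded slope. Let $\N_\tau$ be the space of $T\in\Z$ vanishing on $U_\tau$. These closed subspaces increase with $\tau$. Let $\N_\infty$ be the closure of their union, and let $\Z_0$ be the closure of $\mathrm{Im}\,D\Phi_0+\N_\infty$.

\begin{prop}\label{prop:perturb}
Suppose that $\Phi(0)\in\N_\infty$, and that $\Phi(v)\in\Z_0$ for small $v$. For all large $\tau$ there is $v_\tau\in H^{k+2}_\nu(\Omega)$ such that $E(\hat g+v_\tau)=0$ on $U_\tau$ and
\begin{equation}\label{vtau}
\Vert v_\tau\Vert_{k+2,\nu}\leq C\,\mathrm{dist}(\Phi(0),\N_\tau)\longrightarrow0.
\end{equation}
If $\Z_0=\Z$, then $\hat g+v_\tau$ is unobstructed on $U_\tau$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:codim}, the spaces $\mathrm{Im}\,D\Phi_0+\N_\tau$ are closed and of finite codimension in $\Z$. They increase with $\tau$, so they equal $\Z_0$ from some $\tau_0$ on. Thus
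\[ F(v,S)=\Phi(v)-S,\qquad S\in\N_{\tau_0}, \]
is a smooth map into $\Z_0$ with surjective derivative at the origin. By Graves' theorem \cite{Gr}, each $T\in\Z_0$ near $F(0,0)$ has a preimage of norm at most $C\Vert T-F(0,0)\Vert$. Taking $T\in\N_\tau$, we obtain $v_\tau$ satisfying \eqref{vtau} with $\Phi(v_\tau)\in\N_\tau$.

Put $\tilde g=\hat g+v_\tau$. We claim that for large $\tau$ and $S\in\D$,
\begin{equation}\label{unique}
\Pi S=0\ \text{ and }\ \dv_{\tilde g}S=0\ \text{ on }U_\tau\quad\Longrightarrow\quad S=0\ \text{ on }U_\tau.
\end{equation}
Indeed, causality gives $S=B(\dv_{\hat g}-\dv_{\tilde g})S$ on $U_\tau$. So $\Vert S\Vert\leq C\Vert v_\tau\Vert\Vert S\Vert$ in $H^k_\nu(U_\tau)$, with $C$ independent of $\tau$, and the claim follows. Applying it to $S=\G(\tilde g)$, we find $E(\tilde g)=0$ on $U_\tau$.

Suppose now that $\Z_0=\Z$. Let $T\in H^k_\nu(\Omega)$ have $\dv_{\tilde g}T=0$, so that $T\in\D$. Surjectivity is an open condition, so $\mathrm{Im}\,D\Phi_{v_\tau}+\N_{\tau_0}=\Z$ for large $\tau$. Hence there is $v$ such that $S=T-D\G_{\tilde g}v$ has $\Pi S\in\N_{\tau_0}$. Since $\G(\tilde g)=0$ on $U_\tau$, the linearized Bianchi identity gives $\dv_{\tilde g}S=0$ there. Now apply \eqref{unique}.
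\end{proof}

When $M$ is closed we take $\Omega=\{0<x<2\}$, $\Omega'=\{0<x<1\}$ and $U'=\emptyset$. In this case {\em the hypotheses of Proposition \ref{prop:perturb} hold as soon as $\G(\hat g)\in\D_M$}. To see this, note that $\G(\hat g+v)-\G(\hat g)\in\D_M$ for small $v\in C_c^\infty(X)$, and so for all small $v$ by continuity. Moreover $\Pi\D_M\subset\N_\infty$ by causality.

\subsection{The proof of Theorem \ref{thm:main}}
Suppose first that $M$ is closed. By the Ferrand-Obata-Schoen theorem, in the form proved by Frances \cite{Fr} for all of our geometries, either $M$ is the standard boundary sphere of $\K H^m$ or its automorphism group is compact. In the first case we use the hyperbolic metric. In the second we average, to make $\gamma$ and $\V_2$ invariant. Theorem \ref{thm:dense}(b) and Proposition \ref{prop:perturb} then give a metric $g_\infty\in g+H^{k+2}_\nu$ with $E(g_\infty)=0$ near $M$.

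Now let $M$ be noncompact. Choose an exhaustion by compact sets $K_j\subset\mathrm{int}\,K_{j+1}$, with $K_{-1}=K_0=\emptyset$, such that $M\setminus K_j$ has no relatively compact component. We construct metrics $g^{(j)}\in g+H^{k+2}_\nu$ and tents $U^{(j)}$, of height $\phi_j>0$ on $K_j$, such that $g^{(j)}$ is Einstein and unobstructed on $U^{(j)}$. We start with $g^{(0)}=g$ and $U^{(0)}=\emptyset$.

Given $\hat g=g^{(j)}$, let $U'$ have height $\psi\phi_j$, where $0\leq\psi\leq1$ is smooth, supported in $K_j$, and equal to $1$ on $K_{j-1}$. Choose $\Omega'\supset U^{(j)}$ with positive height on $K_{j+1}$. Choose $\Omega\Supset\Omega'$ containing the tent $\tilde U$ given by the unobstructedness of $\hat g$. We claim that
\begin{equation}\label{claim}
T\in\Z,\quad T=0\text{ on }U^{(j)}\quad\Longrightarrow\quad T\in\N_\infty.
\end{equation}
For large $s$, the tensor $(1-\chi_s)T\in\D$ vanishes over a neighborhood of $K_j$. By Theorem \ref{thm:dense}(a) it is a limit of tensors $T_i\in C_c^\infty((M\setminus K_j)\times\R)$. Each $\chi_sT+T_i$ vanishes on some $U_\tau$, and hence so does $\Pi(\chi_sT+T_i)$. These tensors converge to $\Pi T=T$, proving \eqref{claim}.

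In particular $\Phi(0)=\G(\hat g)\in\N_\infty$. Given any $T\in\Z$, there is $v$ with $D\G_{\hat g}v=T$ on $U^{(j)}$. Then $T-D\Phi_0v=\Pi(T-D\G_{\hat g}v)$ lies in $\N_\infty$ by \eqref{claim}. So $\Z_0=\Z$, and Proposition \ref{prop:perturb} applies. Extend $v_\tau$ to $X$, with comparable norm and with support in a compact subset of $\overline X$ independent of $\tau$. Set $g^{(j+1)}=g^{(j)}+v_\tau$ and $U^{(j+1)}=U_\tau$. Here we take $\tau$ so large that $|v_\tau|_g\leq2^{-j-2}$, and that $v_\tau$ is within $2^{-j}$ of zero for a translation invariant metric on $H^{k+2}_\nu$.

The $g^{(j)}$ converge to a metric $g_\infty\in g+H^{k+2}_\nu$. Since $\phi_i\geq\phi_j$ on $K_{j-1}$ for $i\geq j$, we have $E(g_\infty)=0$ on $\{y\in\mathrm{int}\,K_{j-1},\ 0<x<\phi_j(y)\}$ for every $j$. The union of these sets contains a collar $\{0<x\leq\rho\}$.

It remains, in both cases, to make the metric smooth. Take $k$ so large that $H^{k+2}_{loc}\subset C^{l+2}$. By DeTurck-Kazdan \cite{DK}, on the open set where $g_\infty$ is Einstein its harmonic coordinates form a smooth atlas in which it is smooth. This atlas is $C^{l+2}$-compatible with the given one. By \cite[Chapter 2]{Hi}, the identity can be approximated in the strong $C^{l+1}$ topology by diffeomorphisms which are smooth from the given atlas to the harmonic one. Pulling back, we get a smooth Einstein metric $g_+$ with $|\nabla^j(g_+-g_\infty)|\leq x^Q$ for $j\leq l$. Thus $|\nabla^j(g_+-g)|=O(x^\nu)$ for $j\leq l$. As $g$ is regular and $\nu>n-1$, this gives $(ii)$. \qed

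\subsection{The proof of Theorem \ref{thm:neumann}}
Extend $g_F$ to a smooth metric on $X$ and take $\hat g=g_F$. For every $q$, the tensor $\chi_\tau\G(g_F)$ is within $O(e^{-q\tau})$ of $\G(g_F)$ in $\D$. So Proposition \ref{prop:perturb} applies, and the distance in \eqref{vtau} is $O(e^{-q\tau})$ for every $q$.

We first modify its proof to fix a gauge, using the operators of $g_F$. For large $\tau_1$ and $v\in H^{k+2}_\nu(\Omega)$, let $\zeta$ be the decaying solution of $P\zeta=2\beta v$ on $\{t\geq\tau_1-2\}$ with zero boundary values. It exists by exhaustion, since \eqref{kato} provides the barrier $e^{-\nu t}$. Put $\zeta_v=(1-\chi_{\tau_1})\zeta$. Interior estimates give $\Vert\zeta_v\Vert_{k+3,\nu}\leq C\Vert v\Vert_{k+2,\nu}$, with $C$ independent of $\tau_1$. We have $\zeta_v\in H^{k+3}_\nu$, because $\zeta$ decays faster when $v\in C_c^\infty$. The tensor $\Theta v=v-\delta^*\zeta_v$ satisfies $\beta\Theta v=0$ for $t>\tau_1$, and the operator
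\[ v\mapsto D\Phi_0(v-\Theta v)=\tfrac12\Pi\,\Lie_{\zeta_v}\G(g_F) \]
tends to zero in norm as $\tau_1\to\infty$. For a fixed large $\tau_1$ we may therefore replace $F$ by $(v,S)\mapsto\Phi(\Theta v)-S$.

We obtain $h=h_\tau$ with $\Vert h\Vert_{k+2,\nu}=O(e^{-q\tau})$ for all $q$, such that $\beta h=0$ for $t>\tau_1$ and $E(g_F+h)=0$ for $t>\tau$. Considering $t\leq\tau+1$ and $t>\tau$ separately, we see that $f_\tau=E(g_F+h)-E(g_F)$ tends to zero in $H^k_q(\Omega)$ for every $q$. For $t>\tau_1$,
\begin{equation}\label{heq}
L_{g_0}h=2f_\tau+\mathcal Q(h)+(L_{g_0}-L_{g_F})h,
\end{equation}
where $\mathcal Q$ is at least quadratic in $h,\nabla h,\nabla^2h$. The last operator has coefficients which are $O(x)$, together with their derivatives along $M$.

We use the following result of Lee \cite[Propositions D and 6.5]{Lee}, in which $C^{p,\alpha}_\delta=x^\delta C^{p,\alpha}$. On an asymptotically hyperbolic manifold, if $0<\delta<\delta'<n$, $u\in C^{p+2,\alpha}_\delta$ and $Lu\in C^{p,\alpha}_{\delta'}$, then $u\in C^{p+2,\alpha}_{\delta'}$. The corresponding estimate follows from the closed graph theorem. After cutting off, we can apply this on the double of the end of $(X,g_0)$.

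Take $k$ so large that $H^k_{loc}\subset C^{p,\alpha}$ with $p=l+6$. Let $\Lie^j$ denote a product of $j$ Lie derivatives along vector fields on $M$. We claim that for $j\leq p-2$,
\[ \Lie^jh_\tau\to0\quad\text{in }C^{p-j,\alpha}_\nu(\{t>\tau_1+j\}). \]
This is clear for $j=0$. If it holds below $j$, then $\Lie^jh\to0$ in $C^{p-j,\alpha}_{\nu-1}$, since vector fields on $M$ have length $O(x^{-1})$. Apply $\Lie^j$ to \eqref{heq}. The commutator with $L_{g_0}$ involves only $\Lie^ih$ with $i<j$. On the right, each term containing $\Lie^jh$ has a factor $O(x)$. Hence $L_{g_0}\Lie^jh\to0$ in $C^{p-j-2,\alpha}_\nu$, and Lee's result gives the claim.

In the frame $Z_a$ we have $L_{g_0}=-\partial_t^2-n\partial_t+A$, up to $x$ times a second order operator in $\partial_t$ and the $e_a$. The matrix $A$ is zero on tangential trace-free tensors, $n+1$ on mixed ones, and $2n$ on the remaining two components \cite{GL}. So \eqref{heq} shows that
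\[ x^{-n-3/4}(\partial_t^2+n\partial_t-A)h_\tau\to0 \]
uniformly on a fixed collar, together with $l$ derivatives along $M$. The decaying solutions of the homogeneous equation are multiples of $x^n$ on $\ker A$, and are $O(x^{n+1})$ on the other eigenspaces. By variation of constants, $h_\tau=x^{n-2}\kappa_\tau+O(x^{n+3/4})$, where $\kappa_\tau$ is trace-free and tends to zero in $C^l$.

Fix a large $\tau$. On $\{t>\tau\}$ equation \eqref{heq} is elliptic with $f_\tau=-E(g_F)$, so $h\in C^{p,\alpha}_\nu(\{t>\tau+1\})$ for every $p$. The same argument then shows that $\kappa_\tau$ is smooth. We take $g_+=g_F+h$. \qed

\section{The linearized operator}\label{sec:lin}

\subsection{The operator on hyperbolic space}
We need one result about the model, due to Biquard \cite[Sections I.2 and I.4]{Biq}.

\begin{thm}\label{thm:green}
On $\K H^m$, of real dimension at least $4$, the operator $L$ is invertible on $L^2$. For each $\eta>0$, the kernel of its inverse $G_{\K}$ satisfies
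\[ |G_{\K}(p,q)|\leq C_\eta e^{-(Q-\eta)d(p,q)}\qquad\text{when }d(p,q)\geq1. \]
\end{thm}

\begin{lem}\label{lem:model}
Let $0<\delta<Q$. There is $c>0$ such that on $\K H^m$
\begin{equation}\label{sphere}
\int_{\partial B_r(p)}e^{-\delta t}\leq Ce^{(Q-c)r}e^{-\delta t(p)}.
\end{equation}
Moreover, $L$ and $P$ act invertibly on the finite dimensional spaces of tensors $e^{-\delta t}u$, where $u$ has constant components in the frame $Z_0,\dots,Z_n$.
\end{lem}

\begin{proof}
We have $\Delta e^{-\delta t}=-\delta(Q-\delta)e^{-\delta t}$. Geodesic spheres have constant mean curvature, tending to $Q$ as $r\to\infty$. So the mean $\varphi(r)$ of $e^{-\delta t}$ over $\partial B_r(p)$ solves
\[ \varphi''+(Q+o(1))\varphi'+\delta(Q-\delta)\varphi=0, \]
and decays exponentially. The sphere has area $O(e^{Qr})$, which gives \eqref{sphere}.

By \eqref{sphere} and Theorem \ref{thm:green}, the integral defining $G_{\K}(e^{-\delta t}u)$ converges. By equivariance under $N$ and the dilations, the result is again of the same form. So $L$ is surjective on this space. The operator $P$ is injective by \eqref{kato}, which holds on $\K H^m$ without error terms.
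\end{proof}

\subsection{A parametrix}
In the rest of this section, $L,P,\beta,\mathsf J$ and $\dv$ are those of the admissible metric $\hat g$.

\begin{prop}\label{prop:G}
Let $K\subset\overline X$ be a compact set containing $\Omega$. There is a continuous linear map $G$, from tensors in $H^k_\nu$ supported in $K$ to $H^{k+2}_\nu$, such that $f\mapsto LGf-f$ is compact into $H^k_\mu(\Omega)$.
\end{prop}

\begin{proof}
Let $\psi\in C_c^\infty(M)$ equal $1$ on the projection of $K$, and put $\theta=\psi(1-\chi_\tau)$. Fix a compact neighborhood $K'$ of $K\cup(\operatorname{supp}\psi\times\{0\})$ in $\overline X$. Take a partition of unity $\psi_i$ on $\operatorname{supp}\theta$, subordinate to unit balls about points $p_i$, with uniformly bounded overlap and derivatives. Fix a large $r$. For large $\tau$, the chart $\Psi_{p_i}$ identifies the ball of radius $2r$ in $\K H^m$ with a subset of $K'$. In these charts define
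\[ G_rf=\sum_i\vartheta_r\,G_{\K}(\psi_i\theta f) \]
for $f$ supported in $K'$, where $\vartheta_r$ cuts off between the radii $r$ and $r+1$. This is bounded from $H^k_\nu$ to $H^{k+2}_\nu$.

Write $LG_rf=\theta f-\mathcal Rf$. The difference between $\hat g$ and the hyperbolic metric contributes a term to $\mathcal R$ whose norm tends to zero as $\tau\to\infty$, for fixed $r$. The remaining term comes from the derivatives of $\vartheta_r$. Near a point $p$ it involves only those $p_i$ with $d(p,p_i)=r+O(1)$. By Theorem \ref{thm:green} and interior estimates, each contributes at most $Ce^{-(Q-\eta)r}e^{-\nu t(p_i)}\Vert f\Vert_{k,\nu}$ to the local $H^k$ norm. By \eqref{sphere}, applied in the chart at $p$, the sum is at most
\[ Ce^{(\eta-c)r}e^{-\nu t(p)}\Vert f\Vert_{k,\nu}. \]
Taking $\eta<c$, then $r$ large, and then $\tau$ large, we get $\Vert\mathcal R\Vert\leq\frac12$.

The operator $G_0=G_r(I-\mathcal R)^{-1}$ satisfies $LG_0f=f$ where $\theta=1$. So on $K$ we have $f-LG_0f=\theta'(f-LG_0f)$, for a fixed $\theta'\in C_c^\infty(X)$. Let $G_1$ be an interior parametrix for $L$ on $\operatorname{supp}\theta'$, obtained by patching right inverses on small balls. Its error is compact, and supported in a fixed compact subset of $X$. We set $G=G_0+G_1\theta'(I-LG_0)$.
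\end{proof}

\subsection{The proof of Theorem \ref{thm:codim}}
Let $\phi$ be the height of $\Omega$. Choose $\theta_0,\theta_1,\ldots\in C_c^\infty(\overline X)$, supported in $\{x<\phi\}$ and equal to $1$ on $\Omega'$, with $\theta_i=1$ near $\operatorname{supp}\theta_{i+1}$. For $T\in\Z$ put
\[ v=2G\mathsf J^{-1}(\theta_0T),\qquad \omega=\beta v,\qquad S=D\G_{\hat g}v-T\in\D. \]
Below, compactness always refers to the dependence on $T$.

The difference $D\G_{\hat g}v-\mathsf JDE(v)$ is bilinear in $v$ and $E(\hat g)$. Since $\mu<2\nu$, it is compact into $H^k_\mu(\Omega)$. By \eqref{identities} and Proposition \ref{prop:G},
\begin{equation}\label{Seq}
S=-\mathsf J\delta^*\omega+\mathcal KT\qquad\text{where }\theta_0=1,
\end{equation}
with $\mathcal K$ compact into $H^k_\mu(\Omega)$. By the linearized Bianchi identity, $\dv S$ is bilinear in $\nabla v$ and $\G(\hat g)$, so it is compact into $H^{k-1}_\mu(\Omega)$. Taking the divergence of \eqref{Seq}, we find that the same is true of $\theta_1P\omega$.

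Let $0<\delta\leq\mu-1$. Suppose that $\zeta\in H^{k+1}_0$ is supported in $\operatorname{supp}\theta_0$, and that $P\zeta\in H^{k-1}_\delta$. Then $\zeta\in H^{k+1}_\delta$, and
\begin{equation}\label{Pest}
\Vert\zeta\Vert_{k+1,\delta}\leq C\big(\Vert P\zeta\Vert_{k-1,\delta}+\Vert\zeta\Vert_{k,0}\big).
\end{equation}
Indeed, by \eqref{weights} and \eqref{kato} the function $e^{-\delta t}$ is a barrier for $|\zeta|$ at large $t$, so \eqref{Pest} follows from the maximum principle and interior estimates. The barriers $\epsilon e^{-\delta t}+C_\epsilon e^{-\delta't}$, with $\delta'$ slightly larger than $\delta$, show that $\zeta=o(e^{-\delta t})$.

Now $\theta_1\omega$ is bounded into $H^{k+1}_\nu$, and so compact into $H^k_0$. The commutator $[P,\theta_{i+1}]$ has order one, with coefficients $O(x)$. So if $\theta_i\omega$ is compact into $H^k_\delta$ with $\delta\geq0$, then by \eqref{Pest} $\theta_{i+1}\omega$ is compact into $H^{k+1}_{\min(\delta+1,\mu-1)}$. After finitely many steps, \eqref{Seq} shows that some $\theta_iS$ is compact into $H^k_{\mu-1}$. Put $\theta=\theta_{i+1}$. Since $d\theta=O(x)$, the vector field $\dv(\theta S)=\theta\dv S+S(d\theta,\cdot)$ is compact into $H^{k-1}_\mu$. Thus $\theta S$ is compact into $\D$. Finally,
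\[ T+\Pi(\theta S)=D\Phi_0v-\Pi\big((1-\theta)S\big), \]
and the last term vanishes on $\Omega'$ by causality. The left side is a compact perturbation of the identity of $\Z$, so its range is closed and of finite codimension. \qed

\section{The divergence equation on $M\times\R$}\label{sec:div}

\subsection{Preliminary results}
In this subsection the metric is $g_0$ or $g$. We have two ways of solving $\dv T=\alpha$. The first is approximate, and gains a derivative.

\begin{lem}\label{lem:cone}
There is a causal operator $B_1$ such that $B_1$ and $R=I-\dv B_1$ are bounded from $H^j_\delta(\Omega)$ to $H^{j+1}_\delta(\Omega)$, for all $j\geq-1$ and all $\delta$. Both are induced by operators on $X$ which move supports by a bounded distance.
\end{lem}

\begin{proof}
On $\R^{n+1}$ let $\varphi$ be homogeneous of degree zero, smooth on the unit sphere with integral $1$, and supported in a narrow cone. Put $K^a=\varphi z^a|z|^{-n-1}$ and $K^{ab}=K^az^b$. Then $\partial_aK^a$ is the Dirac mass, and $\partial_aK^{ab}=K^b$. So the symmetric tensor
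\[ (\mathcal C\alpha)^{ab}=K^a*\alpha^b+K^b*\alpha^a-\partial_cK^{ab}*\alpha^c \]
solves $\partial_a(\mathcal C\alpha)^{ab}=\alpha^b$ (compare \cite{MT}). The kernels are homogeneous of degree $-n$ and smooth away from the origin, so $\mathcal C$ is locally pseudodifferential of order $-1$.

Cover $\Omega$ by small balls in the charts $\Psi_p$, with bounded overlap. Take a subordinate partition of unity $\psi_i$ and cutoffs $\tilde\psi_i$ equal to $1$ near $\operatorname{supp}\psi_i$, all with uniformly bounded derivatives. Set $B_1\alpha=\sum\tilde\psi_i\,\mathcal C(\psi_i\alpha)$. In each chart $\dv$ differs from the Euclidean divergence by a term of order zero, and this gives the bounds. In the coordinates $(z,s)$ we use the cone $|\dot z|\leq-\epsilon\dot s$. Along its directions $|\dot y|\leq Cx|\dot z|\leq C\epsilon\dot x$. If $C\epsilon\Lambda\leq1$, then $x-\phi(y)$ is nondecreasing along them whenever $\phi$ has Lipschitz constant at most $\Lambda$. This proves causality.
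\end{proof}

The second way is exact, but loses derivatives. Call a tensor {\em radial} if it has the form
\[ T=u\,\partial_t\otimes\partial_t+W\otimes\partial_t+\partial_t\otimes W, \]
with $W$ tangent to $M$. Write the volume form of the slices as $e^{Qt}J\,dy$, where $dy$ is that of $\gamma+\gamma'$. The function $J$ is smooth and positive on $\overline X$, and $J=1$ for $g_0$. With $W_a=\langle W,Z_a\rangle$ and $\alpha_a=\langle\alpha,Z_a\rangle$, the equation $\dv T=\alpha$ reads
\begin{equation}\label{radial}
\partial_t\big(e^{(Q+w_a)t}JW_a\big)=e^{(Q+w_a)t}J\alpha_a,\qquad
\partial_t\big(e^{Qt}Ju\big)=e^{Qt}J(\alpha_0-\dv W).
\end{equation}

\subsection{The proof of Theorem \ref{thm:B}}
We first treat $g_0$. Integrating \eqref{radial} all the way from infinity would not control the tangential derivatives, so we integrate over a long finite distance $r$. Let $\mathcal B_r\alpha$ be the radial tensor with
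\[ W_a(t)=-\int_0^re^{(Q+w_a)s}\alpha_a(t+s)\,ds,\qquad
u(t)=-\int_0^re^{Qs}(\alpha_0-\dv W)(t+s)\,ds. \]
The error $\mathcal E_r\alpha=\alpha-\dv\mathcal B_r\alpha$ has components
\[ e^{(Q+w_a)r}\alpha_a(t+r),\qquad e^{Qr}(\alpha_0-\dv W)(t+r). \]
Both operators are causal, and bounded from $H^{k+1}_\mu(\Omega)$ to $H^k_\mu(\Omega)$ for fixed $r$. Since $\mu>Q+w$, we have $|W|\leq Ce^{-\mu t}\Vert\alpha\Vert_{k+1,\mu}$ uniformly in $r$. Moreover $(\dv W)(t+r)$ is the divergence, at level $t$, of $\sum_ae^{-w_ar}W_a(t+r)Z_a$. Hence
\[ \Vert\mathcal E_r\alpha\Vert_{-1,\mu}\leq Ce^{(Q+w-\mu)r}\Vert\alpha\Vert_{k+1,\mu}, \]
with $C$ independent of $r$. Using Lemma \ref{lem:cone}, set
\[ B'=B_1(I+R)+\mathcal B_rR^2+B_1(I+R+\dots+R^{k-1})\mathcal E_rR^2. \]
This is bounded from $H^{k-1}_\mu(\Omega)$ to $H^k_\mu(\Omega)$, and $\dv B'=I-R^k\mathcal E_rR^2$. For large $r$ the last term has norm at most $\frac12$ on $H^{k-1}_\mu(\Omega)$. A Neumann series then gives a causal right inverse $B_0$ of $\dv_{g_0}$.

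Now write $\dv_{\hat g}=\dv_{g_0}+\Gamma$, where $\Gamma$ has order zero and coefficients in $H^{k+1}_0$. Then $\Gamma B_0$ is compact on $H^{k-1}_\mu(\Omega)$. We claim that $I+\Gamma B_0$ is injective on $H^{k-1}_\mu(U)$, for each tent $U\subset\Omega$ of slope at most $\Lambda$. Granting this, $I+\Gamma B_0$ has a causal inverse over $\Omega$, and we can take $B=B_0(I+\Gamma B_0)^{-1}$.

Suppose that $\alpha=-\Gamma B_0\alpha$ on $U$, and consider the tents $U[s]=U\cap\{t>s\}$. The norm of $\Gamma B_0$ over $U[s]$ tends to zero as $s\to\infty$, so $\alpha=0$ on some $U[s]$. If $T\in H^k_\mu(\Omega)$ vanishes on $U[s]$, then $T$ agrees on $U[s-\epsilon]$ with $T(t)-T(t+\epsilon)$, where we translate the components. This difference has $H^{k-1}_\mu$ norm at most $C\epsilon\Vert T\Vert_{k,\mu}$. We apply this to $T=B_0\tilde\alpha$, where $\tilde\alpha$ is any extension of $\alpha|_{U[s-\epsilon]}$ to $\Omega$. It gives $\Vert\alpha\Vert\leq C\epsilon\Vert\alpha\Vert$ in $H^{k-1}_\mu(U[s-\epsilon])$, with $C$ independent of $s$. So $\alpha=0$ on $U[s-\epsilon]$ for a fixed $\epsilon>0$, and after finitely many steps $\alpha=0$ on $U$. \qed

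\subsection{The proof of Theorem \ref{thm:dense}}
The space $\D$ is the same for $\hat g$ and $g$, so we use the metric $g$ throughout. In case (b) put $M'=M$ and $T=\G(g)$. By the Hahn-Banach theorem it suffices to prove $\mathcal F(T)=0$ for every $\mathcal F\in\D^*$ annihilating $\D_{M'}$. We can write
\[ \mathcal F(S)=\ell(S)+Y(\dv S),\qquad \ell\in H^k_\nu(\Omega)^*,\quad Y\in H^{k-1}_\mu(\Omega)^*. \]
Extend $T$ to an element of $H^k_\nu$ which is supported over a compact subset of $M'$ and vanishes for large $x$. Then $\chi_\tau T\in\D_{M'}$ by mollification. Expanding $\mathcal F(\chi_\tau T)=0$, we get
\begin{equation}\label{flux}
\mathcal F(T)=-\lim_{\tau\to\infty}Y\big(T(d\chi_\tau,\cdot)\big).
\end{equation}
We need to find the behavior of $Y$ at infinity.

Choose $t_0$ with $\Omega\subset\{t>t_0+1\}$, and let $X'=M'\times(t_0,\infty)$. The constants below are uniform for tensors supported over a fixed compact subset of $M'$. For $\alpha\in C_c^\infty(X')$, let $B_+\alpha$ be the radial solution of \eqref{radial} which vanishes for $t\leq t_0$. It is $O(x^Q)$, with all its covariant derivatives. Since $\nu<Q$, and $Z_a(t)=e^{-w_a(t-s)}Z_a(s)$ with $t\geq s$ in the integrals, we have
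\begin{equation}\label{Bplus}
\Vert B_+\alpha\Vert_{k,\nu}\leq C\Vert\alpha\Vert_{k',\nu},\qquad k'=k+n+2.
\end{equation}
Here the extra derivatives allow for $\dv W$ and the Sobolev embedding. Define
\[ \Xi(\alpha)=Y(\alpha)+\ell(B_+\alpha). \]
Using $g$ and its volume form, we view $\Xi$ as a distributional vector field on $X'$. For $S\in C_c^\infty(X')$ we have $\mathcal F(S)=0$, so
\begin{equation}\label{LXi}
-\tfrac12\langle\Lie_\Xi g,S\rangle=\Xi(\dv S)=\ell(B_+\dv S-S).
\end{equation}

The right side vanishes when $S$ is radial, so $(\Lie_\Xi g)(\partial_t,\cdot)=0$. Writing $\Xi=f\partial_t+W$, this says that $\partial_tf=0$ and $g_t\partial_tW+df=0$. Therefore
\[ \Xi=f\partial_t+\xi+\Big(\int_t^\infty g_s^{-1}\,ds\Big)df, \]
where $f$ and $\xi$ are a distribution and a distributional vector field on $M'$. Since $g$ is regular, the components of the last term in the frame $Z_a$ are smooth functions of $x\geq0$, with values in distributions on $M'$, and they vanish at $x=0$. The same then holds for its contribution to $\Lie_\Xi g$. Write $[\xi,e_a]=\sum m_a^ce_c$, so that $[\xi,Z_a]=\sum x^{w_a-w_c}m_a^cZ_c$. We see that $x(\Lie_\Xi g)(Z_a,Z_b)$ is also smooth in $x\geq0$.

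Now apply \eqref{LXi} to
\[ S=\vartheta(t-\tau)\psi(y)e^{-Qt}J^{-1}\,Z_a\odot Z_b, \]
with test functions $\vartheta,\psi$. By \eqref{Bplus} the right side is $O(e^{(\nu-Q)\tau})$, which tends to zero. Hence the coefficients of $x^{-1}$ and $x^0$ in $(\Lie_\Xi g)(Z_a,Z_b)$ vanish. For $w_a=1$ and $w_b=2$, the first of these gives $m_a^b=0$. For $w_a=w_b=1$, the second then gives $m_a^b+m_b^a=2f\delta_{ab}$. In other words,
\begin{equation}\label{aut}
[\xi,\V_1]\subset\V_1,\qquad \Lie_\xi\gamma=-2f\gamma\ \text{ on }\V_1.
\end{equation}
By Lemma \ref{lem:finite} below, $\xi$ is a smooth infinitesimal automorphism.

In case (a), each component of $M'$ contains an open set over which $\Omega$ is empty, and over this set $\Xi=0$. By Lemma \ref{lem:finite} we have $\xi=0$, and then $f=0$ and $\Xi=0$. Thus $|Y(\alpha)|\leq C\Vert\alpha\Vert_{k',\nu}$. To recover the lost derivatives, put $j=k'-k$ and use Lemma \ref{lem:cone} to write
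\[ \alpha=\dv S+R^j\alpha\ \text{ on }\Omega,\qquad S=B_1(I+R+\dots+R^{j-1})\alpha. \]
If $\alpha$ is supported at large $t$, then $S$ and $R^j\alpha$ are still supported in $X'$, over a fixed compact subset of $M'$. So $Y(\alpha)=-\ell(S)+Y(R^j\alpha)$, and $|Y(\alpha)|\leq C\Vert\alpha\Vert_{k,\nu}$. By density this applies to $\alpha=T(d\chi_\tau,\cdot)$, which tends to zero in $H^k_\nu$. Hence $\mathcal F(T)=0$ by \eqref{flux}.

In case (b), the flow of $\xi$ preserves $\gamma$ and $\V_2$. So $f=0$ and $\Xi=\xi$, and by Lemma \ref{lem:approx} $\xi$ is a Killing field of every $g_t$. Since $\G(g)\in H^{k'}_\nu$, the estimate \eqref{Bplus} allows us to replace $Y$ by $\Xi$ in \eqref{flux}. This gives
\[ \mathcal F(T)=-\lim_{\tau\to\infty}\int\chi_\tau'(t)\int_M\Ric(g)(\partial_t,\xi)\,dv_{g_t}\,dt. \]
By the Codazzi equation, $\Ric(g)(\partial_t,\cdot)$ restricts on each slice to the $g_t$-divergence of a symmetric tensor. Its integral against a Killing field is zero, so $\mathcal F(T)=0$. \qed

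\medskip
It remains to prove the lemma used above. The proof is an instance of prolongation on filtered manifolds; compare Neusser \cite{Ne}.

\begin{lem}\label{lem:finite}
Let $\xi$ be a distributional vector field on a connected open subset of $M$, satisfying \eqref{aut} for some distribution $f$. Then $\xi$ is smooth. If it vanishes on a nonempty open set, it vanishes identically.
\end{lem}

\begin{proof}
Write $\xi=\sum\xi^ae_a$, and give the expression $e_{i_1}\cdots e_{i_p}\xi^a$ the weight $w_{i_1}+\dots+w_{i_p}-w_a$. After eliminating $f$, \eqref{aut} consists of linear equations of weights $-1$ and $0$. Their top weight parts are the corresponding equations on $N$. The smooth solutions on $N$ are the infinitesimal automorphisms of the flat structure. For $n\geq3$ these form a finite dimensional space, by the Liouville theorem for parabolic geometries \cite{CS}. So for some $r_0\geq1$ there is no nonzero homogeneous polynomial solution of any weight $r\geq r_0$.

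Evaluation at the identity makes the left invariant expressions of weight $r$ on $N$ dual to the polynomial vector fields of weight $r$. For $r\geq r_0$, each such expression is therefore a linear combination of left invariant derivatives of the equations. On $M$ the same identities hold up to terms of lower weight with smooth coefficients, since the commutation relations of the $e_a$ agree with those of $\mathfrak n$ up to such terms. Let $\mathbf u$ be the finite list of all expressions of weight less than $r_0$, evaluated on $\xi$. We conclude that $e_a\mathbf u=A_a\mathbf u$ for $a=1,\dots,n$, with smooth matrices $A_a$. A distributional solution of such a system is smooth, and is determined by its value at one point.
\end{proof}

\end{document}
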